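\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmCS}{Theorem CS}
\newtheorem*{thmHM}{Theorem HM}
\newtheorem*{thmO}{Theorem O}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}

\title[Cubic hypersurfaces that split off two forms]{The Hasse principle for cubic hypersurfaces\\ that split off two forms}
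\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72 (primary), 11E76, 11G05, 14G12 (secondary)}

\begin{document}

\begin{abstract}
We prove the Hasse principle for every rational cubic form in $n\geq 5$ variables that splits off two forms. The bound on $n$ is best possible. The result extends to $(m_1,m_2)$-forms with $m_1\geq 2$ and $m_2\geq 3$, and to certain split systems of $R$ cubic equations in as few as $3R+2$ variables. The proof uses the recent Selmer converse theorem for elliptic curves over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a cubic form $C\in\Z[x_1,\ldots,x_n]$ and the hypersurface $X\subseteq\PP^{n-1}$ on which it vanishes. Real points always exist, so the Hasse principle for $X$ asserts that $X(\Q)\neq\emptyset$ as soon as $X(\Q_p)\neq\emptyset$ for all primes $p$. By work of Demyanov and Lewis the local condition is automatic for $n\geq 10$. For $n\leq 9$ it can fail.

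Rational points were found on all such $X$ by Davenport \cite{Dav} for $n\geq16$, and by Heath-Brown \cite{HB07} for $n\geq14$. Smaller values of $n$ were then reached for forms with separated variables. One says that $C$ \emph{splits off a form}, or is an \emph{$(m_1,m_2)$-form}, if
\begin{equation}\label{split}
C(\bx)=C_1(\bx_1)+C_2(\bx_2),
\end{equation}
where $C_1,C_2$ are non-zero integral cubic forms in disjoint sets of $m_1$ and $m_2$ variables and $m_1+m_2=n$. If $C$ is a sum of three such forms, in $n_1$, $n_2$ and $n_3$ variables, then it \emph{splits off two forms}. Browning \cite{Bro} obtained $X(\Q)\neq\emptyset$ for $n\geq13$ when $C$ splits off a form, and Xue and Dai \cite{XD} did so for $n\geq 11$ when $C$ splits off two forms. All of these results are contained in the recent theorem of Bonolis, Browning, Glas and Wang \cite{BBGW} that $n\geq10$ suffices for every cubic form. For the forms studied by Xue and Dai, we determine the exact range in which the Hasse principle holds.

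\begin{theorem}\label{TH1}
Suppose that $n\geq5$ and that $C$ splits off two forms. If $X(\Q_p)\neq\emptyset$ for every prime $p$, then $X(\Q)\neq\emptyset$.
\end{theorem}

Nothing is assumed about the singularities of $X$. The statement is false for $n=4$, since Cassels and Guy \cite{CG} showed that
\begin{equation}\label{CG}
5x_1^3+12x_2^3+9x_3^3+10x_4^3
\end{equation}
has a non-trivial zero over every $\Q_p$ but none over $\Q$.

In fewer than ten variables, Hooley \cite{Hoo} proved the Hasse principle for non-singular nonary forms, and Baker \cite{Bak} showed that diagonal forms in seven variables have rational zeros. Diagonal forms in four and five variables were studied by Heath-Brown \cite{HB99} under a parity conjecture. Swinnerton-Dyer \cite{SD} deduced the Hasse principle for diagonal forms in five variables from the conjectural finiteness of Tate--Shafarevich groups. For singular hypersurfaces there is the following result of Colliot-Th\'el\`ene and Salberger.

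\begin{thmCS}[\cite{CS}]
The Hasse principle holds for a cubic hypersurface in $\PP^{n-1}$ over $\Q$, with $n\geq4$, if it has a set of three conjugate singular points.
\end{thmCS}

Xue and Dai \cite[Theorem 1.2]{XD} also treated $(m_1,m_2)$-forms with $m_1\geq4$ and $m_2\geq5$. Our next theorem lowers both bounds by two, and it implies Theorem \ref{TH1}.

\begin{theorem}\label{TH2}
Suppose that $C$ is an $(m_1,m_2)$-form with $m_1\geq2$ and $m_2\geq3$. If $X(\Q_p)\neq\emptyset$ for every prime $p$, then $X(\Q)\neq\emptyset$.
\end{theorem}

This comes in turn from a result in which the number of equations is arbitrary.

\begin{theorem}\label{TH3}
Let $C_1,\ldots,C_s$, with $s\geq 2$, be integral cubic forms in disjoint sets of variables. Suppose that $C_1$ is irreducible over $\Q$ and that $C_2,\ldots,C_s$ are absolutely irreducible. Let $(a_{ij})$ be any rational $R\times s$ matrix. If the system
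\begin{equation}\label{system}
\sum_{j=1}^s a_{ij}C_j(\bx_j)=0\quad(1\leq i\leq R),\qquad C_1(\bx_1)\cdots C_s(\bx_s)\neq0
\end{equation}
is soluble over every $\Q_p$, then it is soluble over $\Q$.
\end{theorem}

Taking $s=R+1$, with $C_1$ binary and the other forms ternary, gives systems of $R$ cubic equations in $3R+2$ variables. By comparison, the square-root barrier of the circle method lies at $6R$ variables.

As in \cite{Bro} and \cite{XD}, there is a consequence for the values of a cubic form. We call a form \emph{non-degenerate} if its first partial derivatives are linearly independent.

\begin{corollary}\label{CO}
Let $C$ be a non-degenerate cubic form in $n\geq4$ variables that splits off a form. A non-zero rational number is represented by $C$ over $\Q$ if and only if it is represented over every $\Q_p$.
\end{corollary}

We do not use the circle method. The proof of Theorem \ref{TH3} rests on two deep results. The first is due to Heath-Brown and Moroz.

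\begin{thmHM}[\cite{HM}]
Let $f\in\Z[u,v]$ be a binary cubic form that is irreducible over $\Q$, and let $\alpha,\beta,N$ be integers with $N\geq1$. If no prime divides all the values $f(\alpha+Nu,\beta+Nv)$ with $u,v\in\Z$, then these values include infinitely many primes.
\end{thmHM}

The second is the Selmer converse theorem of OpenAI. We write $\Sha(E)$ for the Tate--Shafarevich group.

\begin{thmO}[\cite{OA}]
Let $E$ be an elliptic curve over $\Q$ and let $p$ be a prime. If $\Sel_{p^\infty}(E)$ has $\Z_p$-corank $0$ or $1$, then the rank of $E(\Q)$ equals this corank and $\Sha(E)$ is finite.
\end{thmO}

Theorem O is at present available as a preprint, and all our main results depend on it. We need only the case $p=3$, $j(E)=0$. The converse for curves with complex multiplication at a ramified prime is also the subject of an earlier preprint of Kriz \cite{Kri}.

Our strategy is that of Swinnerton-Dyer \cite{SD}. We look for a number $t$ such that several curves $g(u,v)=tw^3$ are everywhere locally soluble and have the smallest possible Selmer groups. Colliot-Th\'el\`ene and Skorobogatov \cite{CSk} have already used Theorem O to make this method unconditional for certain Kummer surfaces and quartic del Pezzo surfaces. Lowering Selmer ranks one prime at a time follows Mazur and Rubin \cite{MR}, and the use of primes that divide exactly one discriminant follows Harpaz and Skorobogatov \cite{HS}. The idea of matching prime values of one binary cubic form with rational values of another appears in \cite{HM}, where a theorem of Satg\'e \cite{Sat} is applied to some special diagonal equations.

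What lets us treat arbitrary forms is that the two tools complement each other. An absolutely irreducible form can be restricted to many lines, and we choose one on which a first descent is enough. The form then represents a fixed multiple of \emph{every} prime in an arithmetic progression. A binary form leaves no choice of line, but Theorem HM handles it with no descent at all.

In \S2 we choose the lines and reduce everything to Theorem \ref{TH3}. In \S3 we state the result on primes in a progression (Proposition \ref{PR}) and deduce Theorem \ref{TH3} from it. The behaviour of the Selmer groups under twisting is studied in \S4, and Proposition \ref{PR} is proved in \S5. In \S6 we describe the split forms that remain out of reach.

Throughout, zeros of forms are non-trivial, and $v_p$ is the $p$-adic valuation. A form \emph{represents $t$ over $k$} if it takes the value $t$ at a vector with entries in the field $k$. For a cubic form and $t\neq 0$, this depends only on the class of $t$ modulo $k^{*3}$. Dimensions of cohomology groups and Selmer groups are taken over $\F_3$.

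\section{Geometric results on cubic forms}

For a binary cubic form $g=a_0u^3+a_1u^2v+a_2uv^2+a_3v^3$ we write
\begin{align}
D&=a_1^2a_2^2-4a_0a_2^3-4a_1^3a_3-27a_0^2a_3^2+18a_0a_1a_2a_3,\label{disc}\\
H&=(a_1^2-3a_0a_2)u^2+(a_1a_2-9a_0a_3)uv+(a_2^2-3a_1a_3)v^2\notag
\end{align}
for its discriminant and Hessian. In characteristic other than $2$ and $3$, the Hessian vanishes exactly when $g$ is zero or has a triple root.

\begin{lemma}\label{local}
Let $G$ be a cubic form over $\Q_p$.

\textup{(i)} If $G$ has a non-singular zero over $\Q_p$, then it represents every element of $\Q_p^*$.

\textup{(ii)} The same is true if $G$ is non-degenerate and has any zero over $\Q_p$.

\textup{(iii)} Let $g\in\Z_p[u,v]$ be a binary cubic form with $p\nmid 6D$. Then $g$ represents every element of $\Z_p^*$ over $\Q_p$. If $D$ is a quadratic non-residue modulo $p$, then $g$ has a zero over $\Q_p$.
\end{lemma}

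\begin{proof}
In (i) the values of $G$ fill a neighbourhood of $0$, and we may multiply them by cubes.

In (ii) we may assume that the zero is singular and equals $(1,0,\ldots,0)$. Then $G=x_1Q+G'$, where $Q$ and $G'$ do not involve $x_1$, and $Q\neq0$ by non-degeneracy. Fix the other variables so that $Q$ does not vanish, and solve for $x_1$.

In (iii), for $t\in\Z_p^*$ the curve $g(u,v)=tw^3$ has smooth reduction of genus one. It has an $\F_p$-point by Hasse's bound, and hence a $\Q_p$-point. If $w=0$ at this point, we apply (i). If $D$ is a non-residue, then Frobenius acts as a transposition on the roots of $g$ modulo $p$, and the fixed root lifts to $\Q_p$.
\end{proof}

\begin{proof}[Deduction of Theorems \ref{TH1} and \ref{TH2} and Corollary \ref{CO} from Theorem \ref{TH3}]
Let $C$ be as in Theorem \ref{TH2}, written in the shape \eqref{split}. We may assume that neither $C_1$ nor $C_2$ has a rational zero. Both forms are then non-degenerate, and both are irreducible over $\Q$ because $m_1,m_2\geq2$.

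Suppose that $C_2$ has a linear factor over $\Qb$. The corresponding hyperplane has at most three conjugates. Their intersection is a rational subspace on which $C_2$ vanishes, so it is $\{\mathbf 0\}$. Hence $m_2=3$ and $C_2=0$ is a triangle of conjugate lines. Its vertices, together with $\bx_1=\mathbf 0$, give three conjugate singular points of $X$, and Theorem CS applies.

Otherwise $C_2$ is absolutely irreducible. Let $(\bx_1,\bx_2)$ be a zero of $C$ over $\Q_p$. If $C_1(\bx_1)=C_2(\bx_2)=0$, then one of the two forms represents all of $\Q_p^*$, by Lemma \ref{local}(ii). In every case, therefore, the system $C_1+C_2=0$, $C_1C_2\neq0$ is soluble over $\Q_p$. Theorem \ref{TH3} now gives Theorem \ref{TH2}.

In Theorem \ref{TH1}, order the three forms so that $n_1\leq n_2\leq n_3$. The numbers $n_1+n_2$ and $n_3$ are both at least $2$, and their sum is at least $5$. Thus Theorem \ref{TH2} applies.

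Finally, let $C$ be as in Corollary \ref{CO}, and suppose that it represents $a/q\neq 0$ over every $\Q_p$. By Theorem \ref{TH1}, the form $qC(\bx)-aw^3$ has a rational zero. If $w\neq0$ we are done. If $w=0$ we use Fowler's theorem \cite{Fow} that a non-degenerate cubic form in at least three variables with a rational zero represents all of $\Q^*$.
\end{proof}

We now restrict an integral cubic form $G$ in $m$ variables to lines. For a pair $(\by,\bz)\in\A^{2m}$ put
\[
g_{\by,\bz}(u,v)=G(u\by+v\bz).
\]
Its first two coefficients are $a_0=G(\by)$ and $a_1=\nabla G(\by)\cdot\bz$. Let $Z_G\subseteq\A^{2m}_\Z$ be the closed subscheme on which the Hessian of $g_{\by,\bz}$ vanishes.

\begin{lemma}\label{hilbert}
Suppose that $G$ is irreducible over $\Q$, and let $\by\in\Z^m$ satisfy $G(\by)\neq0$. Then $g_{\by,\bz}$ is irreducible over $\Q$ for some $\bz\in\Z^m$.
\end{lemma}

\begin{proof}
The polynomial $G(u\by+\bz)\in\Q[u,\bz]$ has degree $3$ in $u$. It is irreducible, since the substitution $\bz\mapsto\bz-u\by$ turns it into $G(\bz)$. Now apply Hilbert's irreducibility theorem.
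\end{proof}

\begin{lemma}\label{geom}
Suppose that $G$ is absolutely irreducible.

\textup{(i)} The generic fibre of $Z_G$ has codimension at least $2$ in $\A^{2m}_\Q$.

\textup{(ii)} There is a finite set of primes $S_G$, containing $2$ and $3$, with the following property. For each $p\notin S_G$ and each $e\in\{0,1\}$, there is a pair $(\by,\bz)\in\Z_p^{2m}$ such that $g_{\by,\bz}$ has a simple zero in $\PP^1(\F_p)$ and its discriminant satisfies $v_p(D)=e$.
\end{lemma}

In particular, by Lemma \ref{local}(i), the form $G$ represents all of $\Q_p^*$ when $p\notin S_G$.

\begin{proof}
We have $m\geq3$. Work over $\Qb$, and let $Y\subseteq\PP^{m-1}$ be the hypersurface $G=0$. At a smooth point $[\by]$ of $Y$, the second fundamental form is the restriction of the quadratic form $\bz\mapsto a_2$ to the hyperplane $a_1=0$. If it vanished at every smooth point, then the Gauss map would be constant and $Y$ would be a hyperplane. So it is non-zero on a dense open subset $Y_0$ of the smooth locus.

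(i) We count pairs $(P,L)$ in which $L$ is a line meeting $Y$ with multiplicity at least $3$ at $P$. Lines contained in $Y$ are included. The lines through a given $P$ form a $\PP^{m-2}$, and there are three cases.
\begin{itemize}
\item If $P\in Y_0$, then $a_1=a_2=0$ imposes two conditions on $L$. These pairs have dimension at most $(m-2)+(m-4)$.
\item If $P\in Y\setminus Y_0$ has multiplicity at most $2$ on $Y$, there is at least one condition on $L$. These pairs have dimension at most $(m-3)+(m-3)$.
\item The triple points of $Y$ form a linear space of dimension at most $m-4$, because $G$ cannot be written in two variables. These pairs have dimension at most $(m-4)+(m-2)$.
\end{itemize}
Each bound equals $2m-6$, while the lines in $\PP^{m-1}$ form a variety of dimension $2m-4$. The linearly dependent pairs $(\by,\bz)$ have codimension $m-1\geq2$. This proves (i).

(ii) Consider the two subvarieties of $\A^{2m}$ given by
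\[
a_0=0,\ D\neq0\qquad\text{and}\qquad a_0=a_1=0,\ a_2\neq0,\ \nabla G(\by)\neq\mathbf 0.
\]
The first is open in $\{G=0\}\times\A^m$, and it is non-empty because a general line meets $Y$ in three distinct points. The second is a non-empty open subset of a vector bundle over the smooth locus of $\{G=0\}$. Both are therefore geometrically irreducible. By the Lang--Weil estimate they have $\F_p$-points for all large $p$.

Any lift of a point of the first variety settles the case $e=0$. A point of the second can be lifted so that $v_p(a_0)=1$, because $\nabla G(\by)\not\equiv\mathbf 0$. Then \eqref{disc} gives $D\equiv-4a_0a_2^3\pmod{p^2}$, so that $v_p(D)=1$. Moreover $g_{\by,\bz}\equiv v^2(a_2u+a_3v)\pmod p$ has a simple zero.
\end{proof}

The next lemma is an elementary form of Ekedahl's sieve \cite{Eke}.

\begin{lemma}\label{sieve}
Let $Z\subseteq\A^k_\Z$ be a closed subscheme whose generic fibre has codimension at least $2$. Let $\Sigma$ be a finite set of primes such that $Z(\F_p)\neq\F_p^k$ for $p\notin \Sigma$, and let $U_p\subseteq\Z_p^k$ be non-empty open sets for $p\in \Sigma$. Then some point of $\Z^k$ lies in every $U_p$ and lies outside $Z$ modulo every $p\notin \Sigma$.
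\end{lemma}

\begin{proof}
Choose $\mathbf a\in\Z^k\setminus Z(\Q)$ lying in every $U_p$. It lies on $Z$ modulo only finitely many $p\notin\Sigma$. Choose $\mathbf b\in\Z^k$ such that $\mathbf a+\mathbf b$ is outside $Z$ modulo each of these primes, and such that the line $\mathbf a+\lambda\mathbf b$ misses $Z(\Qb)$. This is possible because the second requirement excludes only a set of dimension at most $k-1$.

By the Nullstellensatz, the line meets $Z$ modulo only finitely many $p\notin\Sigma$. For each such $p$, at least one of the classes $\lambda\equiv0$ and $\lambda\equiv1$ avoids $Z$. Take an integer $\lambda$ in these classes that is divisible by a high power of each prime in $\Sigma$.
\end{proof}

\begin{lemma}\label{line}
Let $G$ be absolutely irreducible and let $S\supseteq S_G$ be a finite set of primes. Suppose that $G$ represents $1$ over $\Q_p$ for each $p\in S$. Let $p_1,\ldots,p_r$ be distinct primes outside $S$, and fix $j$ with $1\leq j\leq r$. Then there is a pair $(\by,\bz)\in\Z^{2m}$ for which $g=g_{\by,\bz}$ has the following properties.

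\textup{(i)} It is irreducible over $\Q$.

\textup{(ii)} Over $\Q_p$, it represents $1$ if $p\in S$, and every element of $\Z_p^*$ if $p\notin S$.

\textup{(iii)} It has a zero over each $\Q_{p_i}$. Moreover $v_{p_j}(D)=1$, and $p_i\nmid D$ for $i\neq j$.
\end{lemma}

\begin{proof}
By Lemma \ref{hilbert} and Chebotarev's theorem, there is a prime $p_0\notin S\cup\{p_1,\ldots,p_r\}$ modulo which some $g_{\by,\bz}$ is irreducible. Put $\Sigma=S\cup\{p_0,\ldots,p_r\}$. We define non-empty open sets $U_p\subseteq\Z_p^{2m}$ by the following conditions.
\begin{itemize}
\item For $p\in S$, the value $G(\by)$ is a non-zero cube in $\Q_p$.
\item For $p=p_0$, the form $g_{\by,\bz}$ is irreducible modulo $p$.
\item For $p=p_i$ with $i\geq1$, the pair is as in Lemma \ref{geom}(ii), with $e=1$ if $i=j$ and $e=0$ otherwise.
\end{itemize}
By Lemma \ref{geom}, we may apply Lemma \ref{sieve} to $Z_G$. The resulting form $g$ satisfies (i), (iii) and the first half of (ii).

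For $p\notin S$, the reduction of $g$ is non-zero and has no triple root. So either it is separable or it has a simple zero in $\PP^1(\F_p)$. Parts (iii) and (i) of Lemma \ref{local} give the second half of (ii).
\end{proof}

\section{Prime values of cubic forms}

Let $d$ be a non-zero integer, and let $S$ be a finite set of primes containing the prime divisors of $6d$. Denote by $\mathcal P(S,d)$ the set of primes $q\notin S$ such that
\begin{itemize}
\item $q\equiv2\pmod3$;
\item $q$ is a cube in $\Q_p$ for every $p\in S$;
\item $\bigl(\frac dq\bigr)=-1$, unless $d$ is a square.
\end{itemize}
This set is infinite. Indeed, some prime $q_0\notin S$ satisfies the first and third conditions. Every prime congruent to $q_0^3$ modulo $36|d|\prod_{p\in S}p$ then satisfies all three.

\begin{proposition}\label{PR}
Let $G_1,\ldots,G_r$ be absolutely irreducible integral cubic forms, each of which represents $1$ over every $\Q_p$. Let $d$ and $S$ be as above, with $S\supseteq S_{G_1}\cup\cdots\cup S_{G_r}$. Then there are a product $b$ of distinct primes from $\mathcal P(S,d)$, and coprime positive integers $c$ and $N$, such that each $G_j$ represents $b\ell$ over $\Q$ for every prime $\ell\equiv c^3\pmod N$.
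\end{proposition}

The empty product $b=1$ is allowed. The proposition is proved in \S5. Its counterpart for a binary form comes from Theorem HM.

\begin{lemma}\label{prime}
Let $f\in\Z[u,v]$ be a binary cubic form that is irreducible over $\Q$, and let $b$ be a positive integer that $f$ represents over every $\Q_p$. Let $c$ and $N$ be coprime positive integers. Then $f$ represents $b\ell$ over $\Q$ for infinitely many primes $\ell\equiv c^3\pmod N$.
\end{lemma}

\begin{proof}
Let $d$ be the discriminant of $f$. After replacing $N$ by a multiple and $c$ by a suitable lift, we may assume that $6bd\mid N$. For each $p\mid N$ choose $\bw_p\in\Q_p^2$ with $f(\bw_p)=b$. If $\bw\in\Z[1/N]^2$ is close enough to all the $\bw_p$, then $f(\bw)/b$ is an integer congruent to $1$ modulo $N$.

For large $k$, the form $b^{-1}f(\lambda\bw+N^k(u,v))$ in the variables $\lambda,u,v$ has integer coefficients. Let $\mathbf e_1,\mathbf e_2$ be a basis of the lattice $\Lambda=\Z\bw+N^k\Z^2$. Then
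\[
f_1(u,v)=b^{-1}f(u\mathbf e_1+v\mathbf e_2)
\]
has integer coefficients and is irreducible over $\Q$.

Write $c\bw=\alpha\mathbf e_1+\beta\mathbf e_2$. Every value $f_1(\alpha+Nu,\beta+Nv)$ is congruent to $c^3$ modulo $N$, and so is coprime to $N$. If $p\nmid N$, then $p\geq5$ and $\Lambda\otimes\Z_p=\Z_p^2$. Hence $f_1$ is separable modulo $p$ and does not vanish on all of $\F_p^2$. Thus the values have no fixed prime divisor, and Theorem HM completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH3}]
Let $L\subseteq\Q^s$ be the kernel of the matrix $(a_{ij})$, and put $S_0=S_{C_2}\cup\cdots\cup S_{C_s}$. By the local hypothesis and weak approximation on $L$, there is a vector $(t_1,\ldots,t_s)\in L$ with non-zero entries such that $C_j$ represents $t_j$ over $\Q_p$ for all $j$ and all $p\in S_0$.

Choose an integer vector $\by$ with $C_1(\by)\in t_1\Q_p^{*3}$ for all $p\in S_0$. On multiplying $(t_1,\ldots,t_s)$ by $C_1(\by)/t_1$, we may assume that $t_1=C_1(\by)$. For $j\geq2$ the form $C_j$ still represents $t_j$ over $\Q_p$ when $p\in S_0$. It also does so when $p\notin S_0$, by the remark after Lemma \ref{geom}.

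Put $G_j=\kappa^3t_j^{-1}C_j$, where the positive integer $\kappa$ makes all these forms integral. It is enough to show that $G_1,\ldots,G_s$ have a common value $\tau\in\Q^*$. Indeed, $G_j(\bx_j)=\tau$ gives $C_j(\kappa\bx_j)=\tau t_j$, which solves \eqref{system}.

By Lemma \ref{hilbert}, some integral form $f(u,v)=G_1(u\by+v\bz)$ is irreducible. It represents $1$ over $\Q$, since $f(1,0)=\kappa^3$. Let $d$ be its discriminant, and let $S$ consist of $S_0$ and the prime divisors of $d$. Apply Proposition \ref{PR} to $G_2,\ldots,G_s$ to obtain $b$, $c$ and $N$.

We claim that $f$ represents $b$ over every $\Q_p$. If $p\in S$, this holds because $b$ is a cube in $\Q_p$. If $p\notin S$ and $p\nmid b$, it follows from Lemma \ref{local}(iii).

If $p\mid b$, it is enough to show that $f$ has a zero over $\Q_p$. When $d$ is not a square, this follows from $\bigl(\frac dp\bigr)=-1$. When $d$ is a square, $f$ defines a cyclic cubic field unramified outside $S$. The associated cubic Dirichlet character is trivial at $p$, because $p$ is a cube at every prime of $S$. So $p$ splits in this field, and the claim is proved.

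By Lemma \ref{prime}, the form $f$ represents $b\ell$ over $\Q$ for some prime $\ell\equiv c^3\pmod N$. We may take $\tau=b\ell$.
\end{proof}

\section{Estimates on the Selmer groups}

In this section $g\in\Z[u,v]$ is a binary cubic form of discriminant $D$, irreducible over $\Q$, and $t$ is a positive integer. Consider the curves
\[
\Gamma_t:\ g(u,v)=tw^3,\qquad E_t:\ y^2=x^3+16Dt^2,\qquad E_t':\ y^2=x^3-432Dt^2.
\]
We first recall the classical relation between them; see also \cite{BES}.

The covariant $J=g_uH_v-g_vH_u$ satisfies $J^2=4H^3-27Dg^2$. Hence $(x,y)=(4H/w^2,4J/w^3)$ defines a map $\Gamma_t\to E_t'$ of degree $3$, whose fibre over the origin is $g=w=0$.

For the special form $u^2v-\frac14Dv^3$, which also has discriminant $D$, the substitution $(x,y)=(4tw/v,8tu/v)$ identifies the source of this map with $E_t$. The map then becomes the usual $3$-isogeny $\phi:E_t\to E'_t$. The kernels of $\phi$ and of its dual $\phi'$ are
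\[
M=\{O,(0,\pm4t\sqrt D)\},\qquad M'=\{O,(0,\pm12t\sqrt{-3D})\}.
\]
We regard them as Galois modules independent of $t$. They are $\F_3$ twisted by the characters of $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$ respectively.

Any two binary cubic forms of discriminant $D$ are equivalent under $\mathrm{SL}_2(\Qb)$. So $\Gamma_t\to E'_t$ is a twist of $\phi$. Its class $\delta(t)\in H^1(\Q,M)$ is the class of the fibre over the origin. Thus $\delta(t)$ becomes trivial over a field exactly when $g$ has a zero there. In particular $\delta(t)\neq0$.

For each place $p$ of $\Q$, let
\[
L_p(t)\subseteq H^1(\Q_p,M),\qquad L'_p(t)\subseteq H^1(\Q_p,M')
\]
be the images of $E'_t(\Q_p)/\phi E_t(\Q_p)$ and $E_t(\Q_p)/\phi'E'_t(\Q_p)$. These groups depend only on the class of $t$ in $\Q_p^*/\Q_p^{*3}$. For a prime $p\nmid6Dt$ they are the unramified subgroups. They define the Selmer groups
\[
V(t)\subseteq H^1(\Q,M),\qquad V'(t)\subseteq H^1(\Q,M').
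\]
Put
\[
h(t)=\dim V(t)+\dim V'(t)-1.
\]
If $g$ represents $t$ over every $\Q_p$, then $\delta(t)\in V(t)$, and so $h(t)\geq0$.

\begin{lemma}\label{point}
If $g$ represents $t$ over every $\Q_p$ and $h(t)=0$, then $g$ represents $t$ over $\Q$.
\end{lemma}

\begin{proof}
The exact sequence $V(t)\to\Sel_3(E_t)\to V'(t)$ gives $\dim\Sel_3(E_t)\leq1$. Hence $\Sel_{3^\infty}(E_t)$ has corank at most $1$, and $\Sha(E_t)$ is finite by Theorem O.

Cassels' alternating pairing \cite{Ca4} on $\Sha(E_t)$ is then non-degenerate, so $\Sha(E_t)[3]$ has even dimension. As a quotient of $\Sel_3(E_t)$, it must vanish. The class of $\Gamma_t$ lies in this group, and therefore $\Gamma_t$ has a rational point. At this point $w\neq0$, because $g$ is irreducible.
\end{proof}

Write $c_p(t)=\dim L_p(t)-\dim M(\Q_p)$. A formula of Cassels \cite{Ca8}, which is also a case of the Greenberg--Wiles formula, states that
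\begin{equation}\label{cassels}
\dim V(t)-\dim V'(t)=\dim M(\Q)-\dim M'(\Q)+\sum_{p\leq\infty}c_p(t).
\end{equation}
The term $c_\infty(t)$ does not depend on $t$, and $c_p(t)=0$ for primes $p\nmid6Dt$.

\begin{lemma}\label{terms}
Let $p\geq5$ be a prime.

\textup{(i)} If $p\equiv1\pmod3$, or if $v_p(D)=1$, then $c_p(t)=0$ for every $t$.

\textup{(ii)} Suppose that $p\equiv2\pmod3$, $p\nmid D$ and $v_p(t)=1$. If $D$ is a square modulo $p$, then $L_p(t)=0$ and $c_p(t)=-1$. Otherwise $L'_p(t)=0$ and $c_p(t)=1$.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the $3$-primary torsion subgroups of $E_t(\Q_p)$ and $E'_t(\Q_p)$. They are finite. Since $p\neq3$, each group of points is the product of this subgroup and a uniquely $3$-divisible group. Therefore
\[
L_p(t)\cong A'/\phi A,\qquad L_p'(t)\cong A/\phi'A',\qquad 3^{c_p(t)}=|A'|/|A|.
\]

If $p\equiv1\pmod 3$, then $-27$ is a sixth power in $\Q_p$. So $E_t\cong E'_t$ over $\Q_p$ and $|A|=|A'|$. If $v_p(D)=1$, then $M(\Q_p)=M'(\Q_p)=0$, whence $A=A'=0$. This proves (i).

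In (ii), the curves $E_t$ and $E'_t$ become isomorphic over $\Q_p(t^{1/3})$ to $E_1$ and $E'_1$, which have good reduction. Inertia therefore acts on their $3$-power torsion through the automorphisms $(x,y)\mapsto(\zeta x,y)$ with $\zeta^3=1$. All three of these occur, since $v_p(t)=1$. Their fixed points are $M$ and $M'$, so $A=M(\Q_p)$ and $A'=M'(\Q_p)$. Since $-3$ is a non-residue, the pair $(|A|,|A'|)$ is $(3,1)$ if $D$ is a square modulo $p$, and $(1,3)$ otherwise.
\end{proof}

We next record what happens when $t$ is multiplied by a prime. The first lemma concerns only the parity of $h$.

\begin{lemma}\label{parity}
Let $q\nmid 2t$ be a prime with $q\equiv2\pmod3$ that is a cube in $\Q_3$. Then $h(tq)-h(t)$ is odd if $q\nmid D$, and even if $v_q(D)=1$.
\end{lemma}

\begin{proof}
Let $p\neq q$ be a prime. If $p=3$ or $p\equiv2\pmod3$, then $q$ is a cube in $\Q_p$, and so $c_p(tq)=c_p(t)$. If $p\equiv1\pmod3$, both terms vanish by Lemma \ref{terms}(i). Hence \eqref{cassels} gives
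\[
h(tq)-h(t)\equiv c_q(tq)-c_q(t)\pmod2,
\]
and the result follows from Lemma \ref{terms}.
\end{proof}

\begin{lemma}\label{twist}
Let $\ell\nmid6Dt$ be a prime that is a cube in $\Q_p$ for every $p\mid6Dt$.

\textup{(i)} If $\ell\equiv1\pmod3$ and $\bigl(\frac D\ell\bigr)=-1$, then $h(t\ell)=h(t)$.

\textup{(ii)} Suppose that $\ell\equiv2\pmod3$. Put $W=V(t)$ if $\bigl(\frac D\ell\bigr)=1$, and $W=V'(t)$ otherwise. If some class in $W$ has non-zero restriction to $\Q_\ell$, then $h(t\ell)=h(t)-1$. If not, then $h(t\ell)=h(t)+1$.
\end{lemma}

\begin{proof}
The local conditions for $t$ and $t\ell$ agree at every place other than $\ell$. By local duality and the Euler characteristic formula, the groups $H^1(\Q_\ell,M)$ and $H^1(\Q_\ell,M')$ both have dimension $\dim M(\Q_\ell)+\dim M'(\Q_\ell)$. In case (i) this is $0$, so neither Selmer group changes.

In case (ii), suppose first that $D$ is a square modulo $\ell$. Then $H^1(\Q_\ell,M)$ has dimension $1$ and consists of unramified classes, so it equals $L_\ell(t)$. On the other hand $L_\ell(t\ell)=0$, by Lemma \ref{terms}(ii). Thus
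\[
V(t\ell)=\ker\bigl(V(t)\to H^1(\Q_\ell,M)\bigr).
\]
By \eqref{cassels}, the difference $\dim V-\dim V'$ falls by exactly $1$ on passing from $t$ to $t\ell$. If the restriction map is non-zero, then $\dim V$ falls by $1$ and $\dim V'$ is unchanged. If it is zero, then $\dim V$ is unchanged and $\dim V'$ rises by $1$.

When $D$ is a non-residue, the same argument applies with $V$ and $V'$ interchanged.
\end{proof}

\section{Bounding the Selmer ranks}

This section contains the proof of Proposition \ref{PR}. Write $\mathcal P=\mathcal P(S,d)$ and fix distinct primes $p_1,\ldots,p_r\in\mathcal P$. For each $j$, let $g_j$ be the binary form that Lemma \ref{line} attaches to $G_j$ and the index $j$. We use the notation $D_j$, $M_j$, $M'_j$, $\delta_j$, $V_j$, $V'_j$, $h_j$ for the objects of \S4.

The prime $p_j$ divides $D_j$ exactly once, and it divides neither $3d$ nor any other $D_i$. This has two consequences for the field
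\[
K=\Q(\sqrt{-3},\sqrt d,\sqrt{D_1},\ldots,\sqrt{D_r}).
\]
\begin{itemize}
\item[(A)] Every automorphism of $\Q(\sqrt{-3},\sqrt d)$ extends to $K$, with arbitrarily prescribed signs on $\sqrt{D_1},\ldots,\sqrt{D_r}$.
\item[(B)] The group $\Gal(K/\Q)$ acts on $M_1,M'_1,\ldots,M_r,M'_r$ through $2r$ distinct non-trivial characters.
\end{itemize}

Call $t$ \emph{admissible} if it is a product of distinct primes from $\mathcal P$, and every $g_j$ has a zero over $\Q_p$ for every $p\mid t$. Such a $t$ is represented by every $g_j$ over every $\Q_p$. For $p\mid t$ this follows from Lemma \ref{local}(i). For $p\nmid t$ it follows from Lemma \ref{line}(ii), since $t$ is a cube at the primes of $S$. In particular $\delta_j(t)\in V_j(t)$ and $h_j(t)\geq0$.

\begin{lemma}\label{start}
There is an admissible $t$ for which $h_1(t),\ldots,h_r(t)$ all have the same parity.
\end{lemma}

\begin{proof}
Let $I$ be the set of indices $i$ for which $h_i(1)$ is odd, and put $t=\prod_{i\in I}p_i$. This is admissible by Lemma \ref{line}(iii). For every $j$, Lemma \ref{parity} gives
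\[
h_j(t)\equiv h_j(1)+|I\setminus\{j\}|\equiv|I|\pmod2.\qedhere
\]
\end{proof}

\begin{lemma}\label{step}
Let $t$ be admissible. Then there is a prime $\ell$ such that $t\ell$ is admissible and
\[
h_j(t\ell)=|h_j(t)-1|\qquad(1\leq j\leq r).
\]
\end{lemma}

\begin{proof}
Let $T$ consist of $S$ and the prime divisors of $tD_1\cdots D_r$. Let $\chi_1,\ldots,\chi_k$ be a basis for the characters $\Gal(\Qb/\Q)\to\F_3$ that are unramified outside $T$. By class field theory for $\Q$, a prime $\ell\notin T$ is a cube in $\Q_p$ for all $p\in T$ exactly when every $\chi_i$ vanishes on its Frobenius element.

Each index $j$ falls into exactly one of three cases. In each case we choose a module $N_j$ and select some classes in $H^1(\Q,N_j)$.
\begin{itemize}
\item[(a)] If $V'_j(t)\neq0$, take $N_j=M'_j$ and select a non-zero class $\xi_j\in V'_j(t)$.
\item[(b)] If $V'_j(t)=0$ and $\dim V_j(t)\geq2$, take $N_j=M_j$. Select $\delta_j(t)$, together with a class $\xi_j\in V_j(t)$ that is independent of it.
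\item[(c)] If $h_j(t)=0$, take $N_j=M'_j$ and select no class.
\end{itemize}
By (A), there is an element $\sigma\in\Gal(\Qb/\Q)$ that acts trivially on every $N_j$, changes the sign of $\sqrt{-3}$, and changes the sign of $\sqrt d$ if $d$ is not a square.

Represent the selected classes by cocycles, and identify each $N_j$ with $\F_3$ as a group. These cocycles and the $\chi_i$ restrict to homomorphisms $\Gal(\Qb/K)\to\F_3$. We claim that the restrictions are linearly independent. Restriction to $K$ is injective on cohomology, since $[K:\Q]$ is prime to $3$. By (B), the groups $H^1(\Q,N_1),\ldots,H^1(\Q,N_r)$ and $H^1(\Q,\F_3)$ map into distinct eigenspaces for $\Gal(K/\Q)$. The claim follows.

Each of our cocycles $\eta$, including the $\chi_i$, satisfies $\eta(\gamma\sigma)=\eta(\gamma)+\eta(\sigma)$ for $\gamma\in\Gal(\Qb/K)$. By the claim, we can choose $\gamma$ so that $\rho=\gamma\sigma$ satisfies
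\begin{gather*}
\chi_i(\rho)=0\quad(1\leq i\leq k),\\
\xi_j(\rho)\neq0\ \text{ in cases (a) and (b)},\qquad
\delta_j(t)(\rho)=0\ \text{ in case (b)}.
\end{gather*}

Take a finite Galois extension of $\Q$, containing $K$, through which all the cocycles factor. By Chebotarev's theorem, $\rho$ acts on it as a Frobenius element at some unramified prime $\ell\notin T$. Then $\ell\in\mathcal P$, and $\ell$ is a cube in $\Q_p$ for every $p\in T$. Since $\rho$ acts trivially on $N_j$, a selected class is trivial over $\Q_\ell$ exactly when its cocycle vanishes at $\rho$.

In case (b), the class $\delta_j(t)$ is trivial over $\Q_\ell$, so $g_j$ has a zero there. In cases (a) and (c), the number $-3D_j$ is a square modulo $\ell$ while $-3$ is not. Hence $D_j$ is a non-residue, and $g_j$ has a zero over $\Q_\ell$ by Lemma \ref{local}(iii). Thus $t\ell$ is admissible.

Finally we apply Lemma \ref{twist}(ii). In cases (a) and (b) the group $W$ contains $\xi_j$, so $h_j(t\ell)=h_j(t)-1$. In case (c) we have $W=V'_j(t)=0$, so $h_j(t\ell)=1$.
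\end{proof}

\begin{proof}[Proof of Proposition \ref{PR}]
Start from the number $t$ of Lemma \ref{start}, and apply Lemma \ref{step} exactly $\max_jh_j(t)$ times. Each $h_j$ falls to $0$ and afterwards alternates between $1$ and $0$. The initial values have the same parity, so we arrive at an admissible $b$ with
\[
h_1(b)=\cdots=h_r(b)=0.
\]

Let $T$ consist of $S$ and the prime divisors of $bD_1\cdots D_r$, and put
\[
N=36\,|D_1\cdots D_r|\prod_{p\in T}p.
\]
By (A), there is a prime $c\notin T$ with $c\equiv1\pmod3$ and $\bigl(\frac{D_j}c\bigr)=-1$ for all $j$.

Let $\ell\equiv c^3\pmod N$ be a prime. Then $\ell\notin T$, and $\ell$ is a cube in $\Q_p$ for every $p\in T$. Moreover $\ell\equiv1\pmod3$ and $\bigl(\frac{D_j}\ell\bigr)=-1$ for all $j$. Lemma \ref{twist}(i) therefore gives $h_j(b\ell)=0$.

It remains to check that $g_j$ represents $b\ell$ over every $\Q_p$. For $p\in T$ this holds because $b$ is admissible and $\ell$ is a cube. For $p=\ell$ it holds because $g_j$ has a zero over $\Q_\ell$, by Lemma \ref{local}(iii). For all other $p$ it holds because $b\ell$ is a unit. By Lemma \ref{point}, the form $g_j$ represents $b\ell$ over $\Q$, and hence so does $G_j$.
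\end{proof}

\section{Further remarks}

The form \eqref{CG} shows that both hypotheses of Theorem \ref{TH3} are needed. Read as a $(2,2)$-form, it shows that a second form cannot be allowed to be merely irreducible over $\Q$. Read as a $(1,3)$-form, it shows that the irreducibility of $C_1$ cannot be dropped.

Theorem \ref{TH1} settles the range of $n$ for forms that split off two forms. For forms that split off one form we fall short of the full statement. In $n\geq5$ variables, Theorem \ref{TH2} covers every type except $(1,n-1)$, that is, the equations
\[
aw^3=G(x_1,\ldots,x_{n-1}).
\]
These are soluble for $n\geq10$ by \cite{BBGW}, but we do not prove the Hasse principle for them when $5\leq n\leq9$. Here the value that $G$ must take is fixed modulo cubes, whereas \S5 lowers the Selmer ranks by multiplying this value by new primes. One could vary the line instead. However, that changes the field $\Q(\sqrt D)$, and we have no control over the $3$-part of its class group.

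Our argument does not give weak approximation either, since Lemma \ref{point} says nothing about where the rational point lies on $\Gamma_t$.

\begin{thebibliography}{99}

\bibitem{Bak} R. C. Baker, Diagonal cubic equations II, \emph{Acta Arith.} 53 (1989), 217--250.

\bibitem{BES} M. Bhargava, N. Elkies and A. Shnidman, The average size of the 3-isogeny Selmer groups of elliptic curves $y^2=x^3+k$, \emph{J. London Math. Soc.} 101 (2020), 299--327.

\bibitem{BBGW} D. Bonolis, T. Browning, J. Glas and V. Y. Wang, The Artin--Davenport conjecture on cubic forms, arXiv:2610.08226.

\bibitem{Bro} T. D. Browning, Rational points on cubic hypersurfaces that split off a form, with an appendix by J.-L. Colliot-Th\'el\`ene, \emph{Compos. Math.} 146 (2010), 853--885.

\bibitem{Ca4} J. W. S. Cassels, Arithmetic on curves of genus 1, IV, \emph{J. reine angew. Math.} 211 (1962), 95--112.

\bibitem{Ca8} J. W. S. Cassels, Arithmetic on curves of genus 1, VIII, \emph{J. reine angew. Math.} 217 (1965), 180--199.

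\bibitem{CG} J. W. S. Cassels and M. J. T. Guy, On the Hasse principle for cubic surfaces, \emph{Mathematika} 13 (1966), 111--120.

\bibitem{CS} J.-L. Colliot-Th\'el\`ene and P. Salberger, Arithmetic on some singular cubic hypersurfaces, \emph{Proc. London Math. Soc.} 58 (1989), 519--549.

\bibitem{CSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.

\bibitem{Dav} H. Davenport, Cubic forms in sixteen variables, \emph{Proc. Roy. Soc. Ser. A} 272 (1963), 285--303.

\bibitem{Eke} T. Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Paul.} 40 (1991), 53--59.

\bibitem{Fow} J. Fowler, A note on cubic equations, \emph{Proc. Cambridge Philos. Soc.} 58 (1962), 165--169.

\bibitem{HS} Y. Harpaz and A. N. Skorobogatov, Hasse principle for Kummer varieties, \emph{Algebra Number Theory} 10 (2016), 813--841.

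\bibitem{HB99} D. R. Heath-Brown, The solubility of diagonal cubic Diophantine equations, \emph{Proc. London Math. Soc.} 79 (1999), 241--259.

\bibitem{HB07} D. R. Heath-Brown, Cubic forms in 14 variables, \emph{Invent. Math.} 170 (2007), 199--230.

\bibitem{HM} D. R. Heath-Brown and B. Z. Moroz, On the representation of primes by cubic polynomials in two variables, \emph{Proc. London Math. Soc.} 88 (2004), 289--312.

\bibitem{Hoo} C. Hooley, On nonary cubic forms, \emph{J. reine angew. Math.} 386 (1988), 32--98.

\bibitem{Kri} D. Kriz, Supersingular main conjectures, Sylvester's conjecture and Goldfeld's conjecture, arXiv:2002.04767.

\bibitem{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, \emph{Invent. Math.} 181 (2010), 541--575.

\bibitem{OA} OpenAI, The Selmer converse for elliptic curves at every prime, preprint, 2026, \texttt{github.com/openai/math}.

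\bibitem{Sat} P. Satg\'e, Un analogue du calcul de Heegner, \emph{Invent. Math.} 87 (1987), 425--439.

\bibitem{SD} P. Swinnerton-Dyer, The solubility of diagonal cubic surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 891--912.

\bibitem{XD} B. Xue and H. Dai, Rational points on cubic hypersurfaces that split off two forms, arXiv:1211.4215.

\end{thebibliography}

\end{document}
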